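\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}

\title{Conjugate heat kernels and the local topology of limits of Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{dummy}{Dummy}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{claim}[dummy]{Claim}

\begin{document}

\maketitle

\begin{abstract}
We study limits of $n$-dimensional Ricci flows and super Ricci flows on
closed manifolds, in the spacetime distance defined by their conjugate heat
kernels. We prove that every such limit is locally simply connected. No
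bound on curvature, volume or entropy is assumed, so the flows may collapse.
This extends to flows the theorems of Sormani--Wei, Pan--Wei and Wang on
Ricci limit spaces. We also complete a Ricci flow at its singular time by
adding the limits of its conjugate heat kernels, and show that the
fundamental group changes only by killing finite subgroups, whose orders are
bounded by the inverse Gaussian densities.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n$, and let $g(t)$,
$t\in[a,b)$, be a super Ricci flow,
\begin{equation}
\label{eq-flow}
\frac{d}{dt}g \ge -2\ric .
\end{equation}
Equality gives the Ricci flow. Put $\M=M\times[a,b)$ and write $t(x)$ for the
time of $x\in\M$. Let $K(x;y,s)$ be the heat kernel of
$\Box=\frac{d}{dt}-\Delta$. As a function of $(y,s)$ it is the solution of
the conjugate heat equation that tends to a $\delta$-function at $x$, and
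$\nu_{x;s}=K(x;\cdot,s)\,dV_s$ is a probability measure.

For a flow that becomes singular at time $T$, Hamilton and Sesum \cite{HS}
let $t(x)\to T$ and obtained solutions of the conjugate heat equation on all
of $[0,T)$. They proved that the limit is unique for a K\"ahler Ricci flow
that shrinks a Fano manifold to a point with a type I singularity. In
general there are many limits, and Bamler \cite{B2} regards them as the points
of the singular time slice. Fang and Li \cite{FL} treat this slice, blow-ups
and other limits of flows together, by means of the distance
\begin{equation}
\label{eq-distance}
d^*(x,y)=\inf_{a\le s\le t_-}\max\left\{\sqrt{t_+-s},\;
W_1^s(\nu_{x;s},\nu_{y;s})\right\}.
\end{equation}
Here $t_-\le t_+$ are the times of $x$ and $y$, and $W_1^s$ is the
$1$-Wasserstein distance of $g(s)$. Balls $B(x,r)$ and diameters in $\M$
refer to $d^*$.

\begin{definition}
Let $(M_i,g_i(t))$, $t\in[a,b_i)$, be super Ricci flows on closed
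$n$-manifolds, and let $a'\ge a$. A complete, locally compact metric space $Z$
with a time function $t$ is a {\it limit flow} if it is a pointed
Gromov--Hausdorff limit of $(M_i\times[a',b_i),d^*)$ and the time functions
converge. We put $Z^\circ=\{t>a'\}$.

A metric space is {\it locally simply connected} if it is locally path
connected and, for every point $z$ and every $\epsilon>0$, there is $r>0$ so
that all loops in $B(z,r)$ are contractible in $B(z,\epsilon)$.
\end{definition}

By \cite{FL}, every sequence of closed Ricci flows on a common time interval
has a subsequence with such a limit. If the entropy is bounded below, the
limit is smooth outside a set of codimension four (\cite{B2}, \cite{FL}). Our
main result holds at every point, and with or without collapse.

\begin{theorem}
\label{theorem-limit}
For every limit flow $Z$, the space $Z^\circ$ is locally simply connected. In
particular, each of its components has a simply connected universal cover.
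\end{theorem}

For limits of manifolds with $\ric\ge-(n-1)$, Sormani and Wei \cite{SW}
proved that a universal cover exists. Local simple connectivity is due to Pan
and Wei \cite{PW} in the noncollapsed case and to Wang \cite{W1}, \cite{W2}
in general. For closed manifolds these results are contained in Theorem
\ref{theorem-limit}. Indeed $e^{2(n-1)t}g$, $t\in[0,1)$, satisfies
(\ref{eq-flow}), and by Laplacian comparison its $d^*$ is uniformly
comparable to $d_g+|t-t'|^{1/2}$. Menguy's examples \cite{Me} then show that
we cannot ask for local contractibility. The static proofs depend on volume
comparison and on Cheeger--Colding theory. Along a flow, distances can expand
at any rate and lower heat kernel bounds are not expected to hold (see
\cite{B1}), so we need a different argument.

Now let $g(t)$, $t\in[0,T)$, $T<\infty$, be a Ricci flow. Let $\K$ be the set
of all limits of $K(x_i;\cdot)$ with $t(x_i)\to T$. We will see that the
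completion of $(\M,d^*)$ is $\overline{\M}=\M\cup\K$. The pointed Nash entropy
$$\N_x(\tau)=-\int_M K\log K\,dV_{t(x)-\tau}-\frac n2\log(4\pi\tau)-\frac n2$$
is nonpositive and nonincreasing in $\tau$ (see \cite[Section 5]{B1}). The
same formula defines $\N_z$ for $z\in\K$, with $t(z)=T$, and the Gaussian
density of $z$ is $\Theta(z)=\exp\lim_{\tau\to0}\N_z(\tau)\in(0,1]$.

\begin{theorem}
\label{theorem-singular}
Let $g(t)$, $t\in[0,T)$, $T<\infty$, be a Ricci flow on a closed manifold $M$.
\begin{enumerate}
\item[(a)] $\overline{\M}$ is compact and locally simply connected.
\item[(b)] The map $\pi_1(M)\to\pi_1(\overline{\M})$ is onto. Its kernel is
normally generated by finite subgroups $G_z$, $z\in\K$, which are represented
by loops near $z$ and satisfy $|G_z|\le1/\Theta(z)$.
\item[(c)] If the scalar curvature satisfies $R\le C/(T-t)$, then $\K$ is a
deformation retract of $\overline{\M}$, so (a) and (b) hold for $\K$ itself.
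\end{enumerate}
\end{theorem}

Thus a torsion free fundamental group is unchanged at the singular time,
whatever the singularity. For a shrinking space form $S^n/\Gamma$ we have
$G_z=\Gamma$, and the bound in (b) is attained up to a factor of at most
$e/2$. Part (b) is a Riemannian counterpart of the theorems of Koll\'ar
\cite{Ko} and Takayama \cite{Ta} that extremal contractions preserve the
fundamental group. Bamler \cite{B3} used the entropy of a covering to bound
the fundamental group of a noncollapsed ancient flow, and Proposition
\ref{prop-entropy} below localizes that idea.

As in \cite{SW} and \cite{W2}, we prove Theorem \ref{theorem-limit} by showing
that the local coverings which are trivial at scale $\delta$ stabilize as
$\delta\to0$. The new step is to count their sheets with the Fisher
information of the conjugate heat kernel. This is a number between $0$ and $n$
that is monotone in the scale, so on average it is almost constant below some
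scale. A covering that is trivial at scale $\delta$ cannot carry much more
information than the base. On the other hand, at any one point the sheets of
a covering can be in the process of merging only during a bounded range of
scales. Together these facts give a bound that does not depend on $\delta$.

The paper is organized in the following way. Section $2$ collects the estimates
we need on $M$. In section $3$ we lift the conjugate heat kernel to a local
covering and use it to count loops. Theorem \ref{theorem-limit} is proved in
section $4$ and Theorem \ref{theorem-singular} in section $5$.

\section{Parabolic neighborhoods and the Fisher information}

In sections $2$--$4$, $C$ and $c$ are positive constants depending only on
$n$. We call $v$ {\it caloric} if $\Box v=0$. By (\ref{eq-flow}) and the
Bochner formula, every smooth $w$ satisfies
\begin{equation}
\label{eq-bochner}
\Box|\nabla w|^2\le2\langle\nabla\Box w,\nabla w\rangle-2|\nabla^2w|^2 .
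\end{equation}
In particular the heat equation preserves Lipschitz bounds. We use two facts
about super Ricci flows from \cite[Lemma 2.7 and Proposition 3.12]{B1}.
\begin{itemize}
\item $W_1^s(\nu_{x;s},\nu_{y;s})$ is nondecreasing in $s$.
\item For every $s<t(x)$ there is a {\it center} $p\in M$, with
$\int d_s^2(p,\cdot)\,d\nu_{x;s}\le H_n(t(x)-s)$, where
$H_n=(n-1)\pi^2/2+4$.
\end{itemize}
The first fact gives the triangle inequality for $d^*$, as in \cite{FL}, and
$d^*$ induces the usual topology of $\M$.

Let $X_t$, $t\le t(x)$, be the Brownian motion from $x$. It is a path in $\M$
that runs backward in time with generator $\Delta_{g(t)}$, and $X_s$ has law
$\nu_{x;s}$. For a stopping time $\rho$, It\^o's formula reads
\begin{equation}
\label{eq-ito}
F(x)=\E F(X_\rho)+\E\int_\rho^{t(x)}\Box F(X_t)\,dt .
\end{equation}
We apply it to bounded $F$ with $\Box F$ bounded on one side, where it follows
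by localization. If $u$ is caloric and $|\nabla u|\le1$, then $u(X)$ is a
martingale whose quadratic variation grows at rate at most $2$. Hence
\begin{equation}
\label{eq-exit}
\mathbb{P}\big(u(X)\mbox{ rises by }\lambda\mbox{ within time }\sigma\big)
\le e^{-\lambda^2/4\sigma}.
\end{equation}

Given $x$ and $r$ with $s=t(x)-r^2\ge a$, choose a center $p$ at time $s$ and
define
$$u_{x,r}(y)=\int d_s(p,\cdot)\,d\nu_{y;s}=W_1^s(\delta_p,\nu_{y;s}),$$
$$V(x,r,\lambda)=\{y\in\M\,:\,s\le t(y)<t(x)+r^2,\ u_{x,r}(y)<\lambda\}.$$
The function $u_{x,r}$ is caloric, $|\nabla u_{x,r}|\le1$, and
$u_{x,r}(x)\le\sqrt{H_n}\,r$. Put $A_0=\sqrt{H_n}+1\ge3$.

\begin{lemma}
\label{lemma-tube}
If $\lambda\ge A_0r$, then $V=V(x,r,\lambda)$ is path connected and
$B(x,r)\subset V\subset B(x,2\lambda)$.
\end{lemma}

\begin{proof}
If $d^*(x,y)<r$, then $|t(y)-t(x)|<r^2$, and $W_1^s(\nu_{x;s},\nu_{y;s})<r$ by
monotonicity. So $u_{x,r}(y)<A_0r$. If $y\in V$, then using the time $s$ in
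(\ref{eq-distance}) gives $d^*(x,y)<2\lambda$. For the Brownian motion from
$y\in V$, the nonnegative martingale $u_{x,r}(X)$ stays below $\lambda$ with
positive probability. So $y$ is joined in $V$ to the time $s$ slice of $V$,
which is a geodesic ball.
\end{proof}

For a unit vector $\xi$ at $x$ and an orthonormal basis $\xi_j$, put
$$I_{x,\sigma}(\xi)=\int_M(\partial_\xi\log K)^2\,d\nu_{x;t(x)-\sigma},\qquad
J(x,\sigma)=2\sigma\sum_{j=1}^nI_{x,\sigma}(\xi_j).$$
Derivatives of kernels are always taken in the pole $x$. For the Ricci flow,
the bound in the next lemma is due to Bamler \cite{B1} and the monotonicity to
Chow and Koirala \cite{CK}.

\begin{lemma}
\label{lemma-fisher}
$\sigma I_{x,\sigma}(\xi)$ is nonincreasing in $\sigma$ and at most $1/2$. So
$J$ is nonincreasing in $\sigma$, and $0\le J\le n$.
\end{lemma}

\begin{proof}
Let $v$ be caloric and equal to $\partial_\xi\log K$ at time $t(x)-\sigma$.
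Let $\mathcal V(\sigma')$ be the variance of $v$ for $\nu_{x;t(x)-\sigma'}$.
Then $\partial_\xi v(x)=I_{x,\sigma}(\xi)=\mathcal V(\sigma)$. The derivative
$\mathcal V'=2\int|\nabla v|^2d\nu$ is nondecreasing by (\ref{eq-bochner}), and
$\mathcal V(0)=0$. Therefore
$2\sigma|\nabla v(x)|^2\le\mathcal V(\sigma)$, which is the bound. For
$\sigma'<\sigma$, the Cauchy--Schwarz inequality and convexity give
$$(\partial_\xi v(x))^2\le I_{x,\sigma'}(\xi)\,\mathcal V(\sigma')\le
I_{x,\sigma'}(\xi)\,\frac{\sigma'}{\sigma}\,\mathcal V(\sigma),$$
which is the monotonicity.
\end{proof}

The following computation localizes the reverse Poincar\'e inequality of
Bakry and Ledoux (see \cite{BGL}).

\begin{lemma}
\label{lemma-bernstein}
Let $\varphi>0$ be caloric with $|\nabla\varphi|\le1$. Let
$\theta=\varphi^2/14$, or let
$\theta=\big((t-s)^{-1}+14\varphi^{-2}\big)^{-1}$ for $t>s$. If $v$ is
caloric, then
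$$\Box\big(2\theta|\nabla v|^2+v^2\big)\le0,\qquad\mbox{and}\qquad
\Box\big(\theta|\nabla v^{2/3}|^2+v^{4/3}\big)\le0\ \mbox{ if }v>0.$$
\end{lemma}

\begin{proof}
For the second choice of $\theta$ we use $\theta\le\varphi^2/14$ to get
$$\Box\theta+4\frac{|\nabla\theta|^2}{\theta}
=\theta^2\big(-\Box\theta^{-1}+2\theta|\nabla\theta^{-1}|^2\big)
\le\theta^2\Big(\frac1{(t-s)^2}+\frac{14\,(6+8)}{\varphi^4}\Big)\le1 .$$
For the first choice the left hand side equals $|\nabla\varphi|^2\le1$. Let
$(w,\alpha)$ be $(v,0)$ or $(v^{2/3},1/2)$. Then $\Box w=\alpha|\nabla w|^2/w$,
so $\Box w^2=-2(1-\alpha)|\nabla w|^2$, and by (\ref{eq-bochner}),
$$\Box|\nabla w|^2\le-2|\nabla^2w|^2
+4\alpha\frac{\nabla^2w(\nabla w,\nabla w)}{w}-2\alpha\frac{|\nabla w|^4}{w^2}
\le-2(1-\alpha)|\nabla^2w|^2 .$$
It follows that
$$\Box(\theta|\nabla w|^2)\le
\Big(\Box\theta+\frac2{1-\alpha}\frac{|\nabla\theta|^2}{\theta}\Big)|\nabla w|^2
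\le|\nabla w|^2 ,$$
and hence $\Box\big(2(1-\alpha)\theta|\nabla w|^2+w^2\big)\le0$.
\end{proof}

\section{The conjugate heat kernel on a local covering}
\label{section-cover}

Fix $z\in\M$ with $t(z)=0$, and assume $a\le-4$. Fix $A\ge2A_0$ and put
$$u=u_{z,2},\qquad U=V(z,2,5A),\qquad
\Omega=\{x\in\M\,:\,u(x)\le2A,\ |t(x)|\le1\}.$$
By Lemma \ref{lemma-tube}, $u<A$ on $B(z,2)$ and $U\subset B(z,10A)$. By the
monotonicity of $W_1$, $u<3A$ on $B(x,1)$ for all $x\in\Omega$. By
(\ref{eq-exit}), the Brownian motion from $z$ reaches $\{u=2A\}$ before time
$-1$ with probability at most $e^{-A^2/4}$.

Let $\hat U\to U$ be a connected normal covering with deck group $G$. We write
$\hat x$ for a lift of $x$, and $\hat U_s$ for the time $s$ slice. The constants
$C$, $c$ will not depend on $A$ or on the covering.

The flow on $\hat U$ is incomplete, so we keep track of the paths that leave
it. For $-2\le s<t(x)$ let $E_s$ be the disjoint union of $\hat U_s$ and $M$.
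Lift the Brownian motion from $x$ to a path $\hat X$ from $\hat x$. Record
$\hat X_s\in\hat U_s$ if $X$ stays in $U$ until time $s$, and record $X_s\in M$
otherwise. Let $\mu_{\hat x;s}$ be the law of the recorded point. It is a
probability measure on $E_s$ that projects to $\nu_{x;s}$, and
$\mu_{\gamma\hat x;s}=\gamma_*\mu_{\hat x;s}$, where $G$ acts trivially on $M$.

The density $k(\hat x;\zeta)$ of $\mu_{\hat x;s}$ is the minimal heat kernel of
$\hat U$ if $\zeta\in\hat U_s$. If $\zeta\in M$, it is $K$ minus the sum of that
kernel over the lifts of $\zeta$. In both cases $k$ is nonnegative and caloric
in $\hat x$. Interior estimates bound the derivatives of $k$, and hence
$|\nabla k|^2/k$, locally by integrals of $k$ in $\hat x$. This justifies the
differentiations under the integral sign below. We write $\|\cdot\|$ for the
$L^1$ norm of densities, and with $\sigma=t(x)-s$ we put
$$Pf(\hat x)=\int_{E_s}f\,d\mu_{\hat x;s},\qquad
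\hat J(x,\sigma)=2\sigma\int_{E_s}|\nabla\log k|^2\,d\mu_{\hat x;s}.$$

\begin{lemma}
\label{lemma-cover-fisher}
Suppose $u(x)\le3A$ and $\sigma=t(x)-s\le3$. For bounded $f$ we have at $\hat x$
\begin{equation}
\label{eq-gradient}
2|\nabla Pf|^2\le\Big(\frac1\sigma+\frac{14}{A^2}\Big)P(f^2).
\end{equation}
Moreover,
\begin{equation}
\label{eq-moments}
\hat J(x,\sigma)\le n\Big(1+\frac{14\sigma}{A^2}\Big)\le C,\qquad
\int|\nabla\log k|^4\,d\mu_{\hat x;s}\le\frac C{\sigma^2}.
\end{equation}
\end{lemma}

\begin{proof}
Take $s'\in(s,t(x))$, $\varphi=4A-u$ and
$\theta=((t-s')^{-1}+14\varphi^{-2})^{-1}$. Consider
$$F=2\theta|\nabla Pf|^2+(Pf)^2-P(f^2)$$
over the compact subset $\{\varphi\ge0,\ s'\le t\le t(x)\}$ of $U$. It is bounded,
by interior estimates. It satisfies $\Box F\le0$ by Lemma \ref{lemma-bernstein},
and $F\le0$ where $\theta=0$ by Jensen's inequality. Stopping (\ref{eq-ito}) when
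$\theta$ vanishes gives $F(\hat x)\le0$. Letting $s'\to s$ we get
(\ref{eq-gradient}).

For $f$ with a positive lower bound, the same argument gives
$\theta|\nabla(Pf)^{2/3}|^2\le P(f^{4/3})$, and so
$|\nabla Pf|\le C\sigma^{-1/2}\big(P|f|^{4/3}\big)^{3/4}$. The last inequality
extends to all bounded $f$ by approximation and by splitting $f$ into its
positive and negative parts. Since
$\partial_\xi Pf=\int f\,\partial_\xi\log k\,d\mu$, both bounds in
(\ref{eq-moments}) follow by duality.
\end{proof}

\begin{lemma}
\label{lemma-continuity}
Let $x\in\Omega$, $s=t(x)-\sigma'\ge-2$, $0<\sigma<\sigma'$ and $0<\beta\le1$.
With probability at least $1-C\sigma/(\beta^2\sigma')$, the Brownian motion from
$x$ stays in $\{u<3A\}$ until time $t(x)-\sigma$, and
$$\|\mu_{\hat X_{t(x)-\sigma};s}-\mu_{\hat x;s}\|\le\beta .$$
\end{lemma}

\begin{proof}
We may assume $\sigma\le\sigma'/2$. Put $k_0=k(\hat x;\cdot)$, and for
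$k=k(\hat y;\cdot)$ put $F(\hat y)=\int(k-k_0)^2/(k+k_0)$. Then $F\le2$ and
$\|k-k_0\|^2\le2F$. The second derivative of the integrand in $k$ is
$8k_0^2/(k+k_0)^3\le2/k$. By (\ref{eq-moments}),
$-\Box F\le C/\sigma'$ on $\{u\le3A,\ t(x)-\sigma\le t\le t(x)\}$. If $\rho$ is
the exit time from this set, (\ref{eq-ito}) gives
$\E F(\hat X_\rho)\le C\sigma/\sigma'$. The probability of reaching $u=3A$ is at
most $e^{-A^2/4\sigma}\le C\sigma/\sigma'$. The lemma follows from Markov's
inequality.
\end{proof}

For $\zeta\in\hat U_s$ let $q(\hat x;\zeta)=k/K$, where $K$ is evaluated at the
projections of $\hat x$ and $\zeta$. This is the share of the conjugate heat
kernel that lies on the sheet of $\zeta$, and
\begin{equation}
\label{eq-shares}
\sum_{\gamma\in G}q(\hat x;\gamma\zeta)\le1 .
\end{equation}
The average share $m(x;s)=\int_{\hat U_s}q\,d\mu_{\hat x;s}$ controls the loops
near $z$.

\begin{proposition}
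\label{prop-count}
Suppose $m(z;s)\ge m_0>\epsilon>0$ for some $s\in[-1,-1/2]$. If
$r\le c\,\epsilon(m_0-\epsilon)$, the image of $\pi_1(B(z,r),z)$ in $G$ has order
at most $1/(m_0-\epsilon)$.
\end{proposition}

\begin{proof}
We omit $s$ from the notation and put
$|\gamma|=\|\mu_{\gamma\hat z}-\mu_{\hat z}\|$. This function on $G$ is symmetric
and subadditive.

\begin{claim}
There is $C_1=C_1(n)$ so that every $y\in B(z,r)$ has a lift $\hat y$ with
$\|\mu_{\hat y}-\mu_{\hat z}\|<C_1r$.
\end{claim}

\begin{proof}
Let $p$ be the center that defines $u_{z,r}$, and let $D$ be the geodesic ball of
radius $4A_0r$ about $p$ at time $-r^2$. For small $c$, Lemma \ref{lemma-tube}
gives $D\subset\Omega$. Since $u_{z,r}(y)<A_0r$, the Brownian motion from $y$ lies
in $D$ at time $-r^2$ with probability at least $3/4$. Take any lift $\hat y$ and
apply Lemma \ref{lemma-continuity} with $\beta=Cr$. We get a point $\hat y'$ over
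$D$ with $\|\mu_{\hat y'}-\mu_{\hat y}\|\le Cr$. In the same way we get $\hat z'$
over $D$ with $\|\mu_{\hat z'}-\mu_{\hat z}\|\le Cr$. A path of length at most
$8A_0r$ in $D$ lifts to a path from $\hat z'$ to some $\gamma\hat y'$. Along it
$\int|\nabla k|\le C$ by (\ref{eq-moments}). So $\gamma\hat y$ is the required
lift.
\end{proof}

By the claim, the open sets
$O_\gamma=\{\hat y:\|\mu_{\hat y}-\mu_{\gamma\hat z}\|<C_1r\}$ cover the preimage
of $B(z,r)$. If $O_\gamma$ meets $O_{\gamma'}$, then
$|\gamma^{-1}\gamma'|<2C_1r$. Lifting a loop, we see that the image of
$\pi_1(B(z,r),z)$ lies in the group $\Gamma$ generated by the elements with
$|\gamma|<2C_1r$.

Let $N$ be the integer part of $1/(m_0-\epsilon)$. If $\Gamma$ had more than $N$
elements, it would contain a set $S$ of $N+1$ elements that are words of length at
most $N$ in the generators. For small $c$ they satisfy $|\gamma|\le\epsilon$. By
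(\ref{eq-shares}),
$$1\ge\sum_{\gamma\in S}\int_{\hat U_s}q(\hat z;\gamma\zeta)\,d\mu_{\hat z}(\zeta)
=\sum_{\gamma\in S}\int_{\hat U_s}q(\hat z;\cdot)\,d\mu_{\gamma\hat z}
\ge(N+1)(m_0-\epsilon),$$
which is a contradiction.
\end{proof}

It remains to bound $m$ from below. First note that if $S\subset\hat U_s$
projects injectively to $M$, then
\begin{equation}
\label{eq-sheet}
\int_{\hat U_s}(1-q)\,d\mu_{\hat x;s}\le2\big(1-\mu_{\hat x;s}(S)\big).
\end{equation}
Indeed, the integral over $S$ is at most $\int_S(K-k)\le1-\mu_{\hat x;s}(S)$, and
the rest of $\hat U_s$ has measure at most $1-\mu_{\hat x;s}(S)$.

Let $\psi$ be smooth and concave on $[0,1]$, with $\psi(0)=\psi(1)=0$. Put
$$h_\psi(x;s)=\int_{\hat U_s}\psi(q)\,K\,dV_s .$$
We have $0\le\psi\le C_\psi\,q(1-q)$, and for a short time the Brownian motion
stays on one sheet with probability close to $1$. So by (\ref{eq-sheet}), for
$-1\le s<0$ we have $h_\psi(x;s)\to0$ uniformly in $x\in\Omega$ as
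$t(x)\downarrow s$. Since $k$ and $K$ are caloric, for fixed $s$ we have
\begin{equation}
\label{eq-box-h}
\Box h_\psi=\int_{\hat U_s}q\,|\psi''(q)|\,|\nabla\log q|^2\,d\mu_{\hat x;s}.
\end{equation}
The vector $\nabla\log K$ is the conditional expectation of $\nabla\log k$ for the
projection $E_s\to M$. Therefore, for $x\in\Omega$,
\begin{equation}
\label{eq-relative}
\int_{\hat U_s}|\nabla\log q|^2\,d\mu_{\hat x;s}\le\frac{\hat J-J}{2\sigma},\qquad
\int_{\hat U_s}|\nabla\log q|^4\,d\mu_{\hat x;s}\le\frac C{\sigma^2}.
\end{equation}

One choice of $\psi$ is the truncated entropy
$$\psi_\eta(q)=q\log\frac{1+\eta}{q+\eta},\qquad 0<\eta<1.$$
Write $h_\eta$ for its functional and put $L_\eta=\log(1+1/\eta)$. We have
$\psi_\eta\le L_\eta q$ and $q|\psi_\eta''|\le1$, so
\begin{equation}
\label{eq-eta}
0\le h_\eta\le L_\eta,\qquad0\le\Box h_\eta\le\frac{\hat J-J}{2\sigma}.
\end{equation}
This is enough in the noncollapsed case.

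\begin{proposition}
\label{prop-entropy}
For every $Y\ge0$ there is $\Lambda=\Lambda(n,Y)$ with the following property. If
$g(t)$ is a Ricci flow, $t(z)-4r^2\ge a$ and $\N_z(r^2)\ge-Y$, then the image of
$$\pi_1(B(z,r/\Lambda),z)\to\pi_1(B(z,\Lambda r),z)$$
has order at most $e^Y$.
\end{proposition}

\begin{proof}
Rescale so that $r=1$ and $t(z)=0$. Let $\hat U$ be the universal cover of $U$, and
take $s=-1$. The function $\N(x)=\N_x(t(x)+1)$ is nonpositive and tends to $0$
uniformly as $t\downarrow-1$. Differentiating its definition gives
$\Box\N=(J-n)/2\sigma$. By (\ref{eq-moments}) and (\ref{eq-eta}),
$\Box(h_\eta+\N)\le7n/A^2$ in $\Omega$. We stop (\ref{eq-ito}) at $u=2A$ and get
$$h_\eta(z;-1)\le Y+7nA^{-2}+L_\eta e^{-A^2/4}.$$
Extend $q$ by $1$ to the part $M$ of $E_s$, whose measure is at most $e^{-A^2/4}$.
Then $h_\eta=\int_{E_s}\log\frac{1+\eta}{q+\eta}\,d\mu$, and Jensen's inequality
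gives
$$m(z;-1)\ge e^{-h_\eta(z;-1)}-\eta-e^{-A^2/4}.$$
Choose $\epsilon<e^{-Y}/2$ so that $1/(e^{-Y}-2\epsilon)<\lfloor e^Y\rfloor+1$.
Choosing $\eta$ small and then $A$ large, we have $m(z;-1)\ge e^{-Y}-\epsilon$. Now
apply Proposition \ref{prop-count} and recall that $U\subset B(z,10A)$.
\end{proof}

\section{Local simple connectivity of the limit}

We keep the setting of section \ref{section-cover}, now with $A=2A_0$, so that
$e^{-A^2/4}\le e^{-9}$. Without an entropy bound, the image of $\pi_1(B(z,r),z)$ may
be infinite for all $r$ above the collapsing scale. We therefore divide out the very
small loops. For $0<\delta\le1$, call the covering {\it $\delta$-trivial} if every
loop in $U$ of diameter less than $\delta$ lifts to a loop.

Suppose the covering is $\delta$-trivial, $x\in\Omega$, and
$4A_0\sqrt\sigma\le\delta/5$. By Lemma \ref{lemma-tube}, the set
$V(x,\sqrt\sigma,\delta/5)$ is path connected, has diameter less than $\delta$, and
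lies in $\{u<3A\}$. So it lifts homeomorphically to a set containing $\hat x$. We have
$u_{x,\sqrt\sigma}(x)\le\delta/20$. By (\ref{eq-exit}), the probability that
$u_{x,\sqrt\sigma}(X)$ reaches $\delta/10$ within time $\sigma$ is at most
\begin{equation}
\label{eq-kappa}
\kappa(\sigma)=e^{-\delta^2/1600\sigma}.
\end{equation}

We first show that such a covering has hardly more Fisher information than the base
has at a very small scale.

\begin{lemma}
\label{lemma-compare}
Given $\epsilon,\delta\in(0,1]$, the following holds for all $\sigma_0$ that are small
enough in terms of $n$, $\epsilon$ and $\delta$. If the covering is $\delta$-trivial,
$x\in\Omega$ and $\sqrt{\sigma_0}\le\sigma\le1$, then
$$\hat J(x,\sigma)\le J(x,\sigma_0)+\epsilon+C\sigma .$$
\end{lemma}

\begin{proof}
Fix a unit vector $\xi$ at $x$, and let $s=t(x)-\sigma$ and
$S=\sqrt\sigma\,\partial_\xi\log k(\hat x;\cdot)$. For $L\ge1$ let
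$f=S\,1_{\{|S|\le L\}}$ and $\lambda=P(f^2)(\hat x)$. By (\ref{eq-moments}),
\begin{equation}
\label{eq-lambda}
\sqrt\sigma\,\partial_\xi Pf(\hat x)=\lambda\le C,\qquad
\int S^2\,d\mu_{\hat x;s}\le\lambda+CL^{-2}.
\end{equation}
Below, $o(1)$ is a quantity that tends to $0$ with $\sigma_0$, at a rate depending only
on $n$, $L$ and $\delta$.

Identify $V=V(x,\sqrt{\sigma_0},\delta/5)$ with its lift through $\hat x$. Then
$v=Pf-Pf(\hat x)$ is caloric on $V$, and $|v|\le2L$. Let $s_0=t(x)-\sigma_0$. Let $w$ be
the solution of the heat equation on $M$ which at time $s_0$ equals $v$ on $V$ and $0$
elsewhere. Put $\varphi=\delta/10-u_{x,\sqrt{\sigma_0}}$. Let $\rho$ be the time at which
$\varphi(X)$ first vanishes, or $s_0$ if it does not.

The difference $v-w$ is smooth on $V$, is bounded by $4L$, and vanishes at time $s_0$.
Lemma \ref{lemma-bernstein} with $\theta=\varphi^2/14$, together with (\ref{eq-ito}),
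gives $2\theta|\nabla(v-w)|^2\le16L^2\kappa(\sigma_0)$ at $x$. Since
$\varphi(x)\ge\delta/20$,
\begin{equation}
\label{eq-v-w}
|\nabla(v-w)|(x)=o(1).
\end{equation}

Next we use (\ref{eq-ito}) for $v^2$, the estimate (\ref{eq-gradient}), and the fact
that $P(f^2)$ is nonnegative and caloric:
$$\E\,v^2(X_\rho)=2\,\E\int_\rho^{t(x)}|\nabla v|^2\,dt\le
\sigma_0\lambda\Big(\frac1{\sigma-\sigma_0}+\frac{14}{A^2}\Big).$$
Also $\int w^2\,d\nu_{x;s_0}\le\E\,v^2(X_\rho)+4L^2\kappa(\sigma_0)$. Put
$j=\sigma_0I_{x,\sigma_0}(\xi)\le1/2$. By the Cauchy--Schwarz inequality, and because
$\sigma_0/\sigma\le\sqrt{\sigma_0}$,
$$\sigma(\partial_\xi w(x))^2\le\frac{\sigma j}{\sigma_0}\int w^2\,d\nu_{x;s_0}
\le(j+C\sigma)\lambda+o(1).$$
With (\ref{eq-lambda}) and (\ref{eq-v-w}) this gives
$\lambda^2\le(j+C\sigma)\lambda+o(1)$. Hence $\lambda\le j+C\sigma+o(1)$, and
$$\int S^2\,d\mu_{\hat x;s}\le\sigma_0I_{x,\sigma_0}(\xi)+C\sigma+CL^{-2}+o(1).$$
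Sum over an orthonormal basis, and choose first $L$ and then $\sigma_0$.
\end{proof}

The excess $\hat J-J$ has to be integrated against $d\sigma/\sigma$ over a range of
scales that grows as $\delta\to0$, so its smallness is not enough. The next lemma shows
that at each point only a bounded range of scales matters. Put
$$\omega(x,\sigma)=\mu_{\hat x;s}\Big\{\zeta\in\hat U_s\,:\,
\frac23\le q(\hat x;\zeta)\le\frac34\Big\},\qquad s=t(x)-\sigma .$$

\begin{lemma}
\label{lemma-scales}
For every covering and every $x\in\Omega$,
$$\int_0^1\omega(x,\sigma)^{1/4}\,\frac{d\sigma}\sigma\le C.$$
\end{lemma}

\begin{proof}
We will show that for $\sigma<\sigma'\le1$,
\begin{equation}
\label{eq-two-scales}
\omega(x,\sigma)\,\omega(x,\sigma')^2\le C\sigma/\sigma' .
\end{equation}
Then the set of $\sigma$ with $\omega(x,\sigma)>\beta$ has $d\sigma/\sigma$-measure at
most $\log(C/\beta^3)$, and the lemma follows by integrating in $\beta$.

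Let $s'=t(x)-\sigma'$, and assume $\omega'=\omega(x,\sigma')>0$. Let $\gamma\ne1$. At a
point $\zeta\in\hat U_{s'}$ with $q(\hat x;\zeta)\ge2/3$ we have
$k(\gamma\hat x;\zeta)\le k(\hat x;\zeta)/2$, by (\ref{eq-shares}). Hence
\begin{equation}
\label{eq-separated}
\|\mu_{\gamma\hat x;s'}-\mu_{\hat x;s'}\|\ge\omega'/2 .
\end{equation}
Let $S$ be the set of $\hat y\in\hat U_{t(x)-\sigma}$ with
$\|\mu_{\hat y;s'}-\mu_{\hat x;s'}\|\le\omega'/5$. If $S$ contained both $\hat y$ and
$\gamma\hat y$, the left hand side of (\ref{eq-separated}) would be at most $2\omega'/5$.
So $S$ projects injectively to $M$. By (\ref{eq-sheet}) and Lemma
\ref{lemma-continuity},
$$\frac14\,\omega(x,\sigma)\le2\big(1-\mu_{\hat x;t(x)-\sigma}(S)\big)
\le\frac{C\sigma}{\omega'^2\sigma'},$$
which is (\ref{eq-two-scales}).
\end{proof}

For $0<\sigma\le1$ define
$$\bar J(\sigma)=\int_{-1}^0\int_MJ((y,t),\sigma)\,d\nu_{z;t}(y)\,dt .$$
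By Lemma \ref{lemma-fisher} it is nonincreasing, with values in $[0,n]$. The following
proposition is the main estimate of the paper. Its point is that $N$ and $r_1$ do not
depend on $\delta$.

\begin{proposition}
\label{prop-main}
There is $\epsilon_0=\epsilon_0(n)\in(0,1/4]$ with the following property. For every
$\sigma_1\in(0,\epsilon_0]$ there are $N=N(n,\sigma_1)$ and
$r_1=r_1(n,\sigma_1)\in(0,1]$, and for every $\delta\in(0,1]$ there is
$\sigma_0=\sigma_0(n,\sigma_1,\delta)\in(0,\sigma_1^2)$, so that if
\begin{equation}
\label{eq-pinched}
\bar J(\sigma_0)-\bar J(\sigma_1)\le\epsilon_0,
\end{equation}
then the image of $\pi_1(B(z,r_1),z)$ in the deck group of any $\delta$-trivial covering
has order at most $N$.
\end{proposition}

\begin{proof}
Fix a smooth concave $\chi$ on $[0,1]$ with $\chi(q)=q$ for $q\le2/3$ and
$\chi(q)=\frac52(1-q)$ for $q\ge3/4$. Then $0\le h_\chi\le1$. For $x\in\Omega$ let
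$\Phi(x,\sigma)$ be $\sigma\,\Box h_\chi(x;s)$, evaluated at $s=t(x)-\sigma$. Since
$\chi''$ is supported in $[2/3,3/4]$, (\ref{eq-box-h}) and (\ref{eq-relative}) give
\begin{equation}
\label{eq-phi}
\Phi\le C(\hat J-J),\qquad\Phi\le C\omega^{1/2},\qquad\mbox{and so}\qquad
\Phi\le C(\hat J-J)^{1/2}\omega^{1/4}.
\end{equation}

For $\sigma\le\sqrt{\sigma_0}$ and $\sigma_0$ small, (\ref{eq-sheet}) and
(\ref{eq-kappa}) give $\omega\le8\kappa(\sigma)$. So we can choose $\sigma_0$ so that
$\int_0^{\sqrt{\sigma_0}}\Phi\,d\sigma/\sigma\le\sqrt{\epsilon_0}$, and so that Lemma
\ref{lemma-compare} holds with $\epsilon=\epsilon_0$. Put
$D(x)=J(x,\sigma_0)-J(x,\sigma_1)\ge0$. For $\sqrt{\sigma_0}\le\sigma\le\sigma_1$, Lemmas
\ref{lemma-compare} and \ref{lemma-fisher} give
$$\hat J(x,\sigma)-J(x,\sigma)\le D(x)+C\epsilon_0 .$$
By (\ref{eq-phi}) and Lemma \ref{lemma-scales}, for all $x\in\Omega$,
\begin{equation}
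\label{eq-summed}
\int_0^{\sigma_1}\Phi(x,\sigma)\,\frac{d\sigma}\sigma\le C\big(D(x)+\epsilon_0\big)^{1/2}.
\end{equation}

Let $X$ be the Brownian motion from $z$, and let $\mathcal E_t$ be the event that
$u(X)<2A$ during $[t,0]$.

\begin{claim}
\label{claim-time}
If $\epsilon_0$ is small, there is $s\in[-1,-1/2]$ with
$$\bar h(s):=\E\big[1_{\mathcal E_{s+\sigma_1}}h_\chi(X_{s+\sigma_1};s)\big]\le1/10 .$$
\end{claim}

\begin{proof}
Apply (\ref{eq-ito}) between the times $s+\sigma_1$ and $s$, stopping at $u=2A$. Since
$h_\chi\to0$ as $t\downarrow s$,
$$\bar h(s)\le e^{-9}+\E\int_s^{s+\sigma_1}1_{\mathcal E_t}\,\Phi(X_t,t-s)\,\frac{dt}{t-s}.$$
Integrate in $s$ and change the order of integration. By (\ref{eq-summed}), the
Cauchy--Schwarz inequality and (\ref{eq-pinched}),
$$\int_{-1}^{-1/2}\bar h(s)\,ds\le\frac{e^{-9}}2+
C\int_{-1}^0\E\big(D(X_t)+\epsilon_0\big)^{1/2}dt\le\frac{e^{-9}}2+C\sqrt{\epsilon_0}.$$
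The right hand side is less than $1/20$ for small $\epsilon_0$.
\end{proof}

Fix $s$ as in Claim \ref{claim-time}. We have $\psi_\eta\le L_\eta\chi$ for $q\le2/3$ and
$\psi_\eta\le q$ for $q\ge2/3$, so $h_\eta\le1+L_\eta h_\chi$. By (\ref{eq-eta}) and
(\ref{eq-moments}), $\Box h_\eta\le C/\sigma_1$ in $\Omega\cap\{t\ge s+\sigma_1\}$. Applying
(\ref{eq-ito}) between the times $0$ and $s+\sigma_1$ we get
$$h_\eta(z;s)\le1+\frac{L_\eta}{10}+e^{-9}L_\eta+\frac C{\sigma_1}\le\frac{L_\eta}4,$$
once $\eta=\eta(n,\sigma_1)$ is small enough. So the part of $\hat U_s$ where
$\log\frac{1+\eta}{q+\eta}\ge L_\eta/2$ has $\mu_{\hat z;s}$-measure at most $1/2$. The part
$M$ of $E_s$ has measure at most $e^{-9}$. On what remains, $q\ge\sqrt\eta-\eta$. Hence
$$m(z;s)\ge m_0:=\frac25\big(\sqrt\eta-\eta\big),$$
and Proposition \ref{prop-count} with $\epsilon=m_0/2$ finishes the proof.
\end{proof}

We now pass to a limit flow $Z$.

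\begin{lemma}
\label{lemma-paths}
If $x\in Z^\circ$, $d(x,y)<r$ and $Cr^2<t(x)-a'$, then $x$ and $y$ are joined by a path in
$B(x,7A_0r)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma-tube}, points $x_i\to x$ and $y_i\to y$ are joined in $B(x_i,2A_0r)$ for
large $i$. This gives a finite chain from $x$ to $y$ in $B(x,3A_0r)$, with steps shorter than
$r/2$. Repeat this for each step. After the $j$-th repetition, all later points inserted in a
step lie within $6A_0r2^{-j}$ of its initial point. Since $Z$ is complete, the chains converge
to a path.
\end{proof}

Let $\mathbb D$ be the closed disc. A {\it $\delta$-filling} of a loop
$\ell:\partial\mathbb D\to Z$ is an extension $F:\mathbb D\to Z$, not necessarily continuous,
such that each point of $\mathbb D$ has a neighborhood whose image has diameter less than
$\delta$.

\begin{proposition}
\label{prop-filling}
For every $z\in Z^\circ$ and $\epsilon>0$ there is $r>0$ so that every loop in $B(z,r)$ has a
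$\delta$-filling in $B(z,\epsilon)$ for every $\delta>0$.
\end{proposition}

\begin{proof}
After a parabolic rescaling we may assume $t(z)-a'>5$ and $\epsilon\ge11A$. Choose $z_i\to z$
and translate time so that $t(z_i)=0$. Let $U_i$ and $\bar J_i$ be the objects defined above for
$z_i$. By Helly's theorem, a subsequence of the monotone functions $\bar J_i$ converges pointwise
to some $\bar J_\infty$. Choose $\sigma_1\le\epsilon_0$ so that
$$\lim_{\sigma\to0}\bar J_\infty(\sigma)-\bar J_\infty(\sigma_1)<\epsilon_0 .$$
Then for each fixed $\sigma_0$, condition (\ref{eq-pinched}) holds for all large $i$.

Let $G_{i,j}$ be the quotient of $\pi_1(U_i,z_i)$ by the normal subgroup generated by the loops of
diameter less than $1/j$. It is the deck group of a $(1/j)$-trivial covering. Let
$\Gamma_{i,j}\subset G_{i,j}$ be the image of $\pi_1(B(z_i,r_1),z_i)$. By Proposition
\ref{prop-main}, $|\Gamma_{i,j}|\le N$ when $i$ is large in terms of $j$. After passing to a
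diagonal subsequence, $|\Gamma_{i,j}|=N_j$ for all such $i$.

The natural maps $\Gamma_{i,j+1}\to\Gamma_{i,j}$ are onto, so $N_j$ is nondecreasing. Since
$N_j\le N$, it is constant for $j\ge j_0$. Thus $\Gamma_{i,j}\to\Gamma_{i,j_0}$ is an isomorphism
for $j\ge j_0$ and large $i$. Put $r_2=\min\{r_1,1/(3j_0)\}$. A loop at $z_i$ in $B(z_i,r_2)$ is
trivial in $\Gamma_{i,j_0}$. So for every $j\ge j_0$ and all large $i$ it is trivial in $G_{i,j}$.

Let $r=r_2/(4A_0)$ and let $\ell$ be a loop in $B(z,r)$. Subdividing $\ell$ and using Lemma
\ref{lemma-tube}, we find loops $\ell_i$ in $B(z_i,2r)$ that converge uniformly to $\ell$. By the
same lemma, $\ell_i$ can be joined to $z_i$ in $B(z_i,r_2)$. Fix $j\ge j_0$. For large $i$, the loop
$\ell_i$ is then freely homotopic in $U_i$ to a product of conjugates of loops of diameter less than
$1/j$. So it extends to a continuous map into $U_i$ of $\mathbb D$ with finitely many holes, where
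the boundary of each hole has image of diameter less than $1/j$. On each hole, extend the map by one
of its boundary values. Compose with a Gromov--Hausdorff approximation, and replace the values on
$\partial\mathbb D$ by $\ell$. For large $i$ this is a $(2/j)$-filling of $\ell$ in $B(z,11A)$.
\end{proof}

The last step is the construction of a disc by repeated subdivision, which we take from Pan and Wei
\cite{PW} and Wang \cite{W1}.

\begin{proof}[Proof of Theorem \ref{theorem-limit}]
By Lemma \ref{lemma-paths}, $Z^\circ$ is locally path connected. Let $z\in Z^\circ$, and let
$\epsilon$ be so small that the closed ball $W$ of radius $\epsilon$ about $z$ is a compact subset
of $Z^\circ$. Put $\epsilon_j=2^{-j}\epsilon/4$ for $j\ge1$. By Proposition \ref{prop-filling} and
the Lebesgue number lemma, there are $\lambda_j\in(0,\epsilon_j)$ with the following property. Every
loop in $W$ of diameter less than $\lambda_j$ has, for every $\delta$, a $\delta$-filling that stays
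within $\epsilon_j$ of each point of the loop.

Take such a loop, defined on the boundary of a plane triangle, and a $\delta$-filling $F$. Choose a
triangulation of mesh less than $1/j$ such that $F$ maps each of its triangles to a set of diameter
less than $\delta$. Keep the loop on the boundary, use $F$ on the vertices, and map each interior
edge to a path given by Lemma \ref{lemma-paths}. If $\delta$ is small, this extends the loop
continuously to the $1$-skeleton. The extension stays within $2\epsilon_j$ of each point of the
loop, and it maps the boundary of each new triangle to a loop of diameter less than $\lambda_{j+1}$.

Start with a loop in $B(z,\lambda_1/3)$, and repeat this construction in every triangle, for
$j=1,2,\dots$. All values stay within $\lambda_1+2\sum\epsilon_j<3\epsilon/4$ of $z$, so the
construction can be continued. In a triangle produced at step $j$, all later values lie within
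$2\epsilon_j$ of each of its boundary values. We therefore get a uniformly continuous map on the
union of the $1$-skeleta, which is dense. Its continuous extension contracts the loop in
$B(z,\epsilon)$.
\end{proof}

\section{The fundamental group at the singular time}

Let $g(t)$, $t\in[0,T)$, be a Ricci flow with $T<\infty$. Constants may now depend on the flow. If
$t(x_i)\to T$, the solutions $K(x_i;\cdot)$ have integral $1$ at each time. As in \cite{HS},
parabolic estimates give a subsequence that converges smoothly on compact subsets of $M\times[0,T)$
to a positive solution of the conjugate heat equation. By (\ref{eq-distance}) and the monotonicity of
$W_1$, the sequence $x_i$ is Cauchy exactly when $\nu_{x_i;s}$ converges for every $s<T$. Hence the
completion of $\M$ is $\overline{\M}=\M\cup\K$, and it is compact.

\begin{proof}[Proof of Theorem \ref{theorem-singular}]
(a) The space $\overline{\M}$ is the limit flow of a constant sequence. Theorem \ref{theorem-limit}
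applies where $t>0$, and near $t=0$ the space is a manifold with boundary.

(b) By (a) and compactness, all loops of small diameter are contractible in $\overline{\M}$, and
uniformly close loops are homotopic. The maps
$$\Psi_\lambda(y,t)=(y,\max\{t,\lambda\}),\qquad y\in M,\quad0\le\lambda<T,$$
extended by the identity on $\K$, let us move loops and discs into $\{t\ge T/2\}$. There, by Lemma
\ref{lemma-tube}, every loop is a uniform limit of loops in $\M$. So
$\pi_1(M)=\pi_1(\M)\to\pi_1(\overline{\M})$ is onto.

Let $z\in\K$ and $x_i\to z$, with $x_i\in\M$. For all small $\tau$ we can choose $Y$ with
$$-Y<\N_z(\tau),\qquad e^Y<\lfloor1/\Theta(z)\rfloor+1 .$$
By the smooth convergence of the kernels, $\N_{x_i}(\tau)\ge-Y$ for large $i$. By Proposition
\ref{prop-entropy}, for $r\le\sqrt\tau/\Lambda$ the image of $\pi_1(B(x_i,r),x_i)$ in $\pi_1(M)$ has
order at most $1/\Theta(z)$. Take $r$ so small that loops of diameter at most $2r$ are contractible in
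$\overline{\M}$. Let $O_z$ be the ball of radius $r/(4A_0)$ about $z$ in $\overline{\M}$, fix $i$ with
$x_i\in O_z$, and let $G_z$ be the image just described. Then $G_z$ lies in the kernel. By Lemma
\ref{lemma-tube}, every point of $O_z\cap\M$ is joined to $x_i$ in $B(x_i,r)$. So every loop in
$O_z\cap\M$ is conjugate to an element of $G_z$.

Conversely, suppose a loop in $M\times\{T/2\}$ bounds a disc in $\overline{\M}\cap\{t\ge T/2\}$. Cover
this compact set by the balls $O_z$ and by simply connected open subsets of $\M$. Triangulate the disc
finely, move the interior vertices slightly into $\M$, and replace the interior edges by paths of small
diameter in $\M$, using Lemma \ref{lemma-tube}. The boundary of each triangle is now a loop in $\M$ that
lies in one set of the cover. So the original loop is a product of conjugates of elements of the groups
$G_z$.

(c) We use the following known argument (compare \cite{ZZ}). Let $y\in M$, $t<t'<T$ and $\tau=t'-t$. The
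constant curve at $y$ has reduced length at most
$$\frac1{2\sqrt\tau}\int_t^{t'}\sqrt{t'-s}\,\frac C{T-s}\,ds\le C,$$
as in \cite[Section 4]{HS}. Perelman's lower bound \cite[Corollary 9.5]{P} then gives
$K((y,t');y,t)\ge c\tau^{-n/2}$. The scalar curvature and the Nash entropy are bounded below along the
flow, so Bamler's upper bound \cite[Theorem 7.2]{B1} gives
$$K((y,t');y,t)\le C\tau^{-n/2}e^{-d_t^2(p,y)/9\tau},$$
where $p$ is a center of $(y,t')$ at time $t$. Hence $d_t(p,y)\le C\sqrt\tau$, and
$$d^*\big((y,t),(y,t')\big)\le C\sqrt{t'-t}.$$
It follows that $\Psi_\lambda$ converges uniformly, as $\lambda\to T$, to a retraction onto $\K$. So $\K$
is a strong deformation retract of $\overline{\M}$. A retract of a locally simply connected space is
locally simply connected, and (c) follows.
\end{proof}

The hypothesis of (c) holds for the K\"ahler Ricci flow, by Perelman in the Fano case (see \cite{ST}) and
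by Jian and Song \cite{JS} in general. Without it, our results concern the spacetime and not its
individual time slices, because the paths and discs that we construct go back in time. We do not know the
answer to the following.

\medskip

{\bf Question:} Is $\K$ locally simply connected for every Ricci flow on a closed manifold?

\end{document}
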